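\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\opt}{\textnormal{OPT}}
\newcommand{\pen}{\textnormal{pen}}
\newcommand{\eps}{\varepsilon}
\newcommand{\boldnoindent}[1]{\smallskip\noindent{\bf\boldmath #1.} \ }
\newcommand{\case}[1]{\smallskip\noindent{\bf\boldmath #1:} }

\begin{document}

\title{\Large Two-connected spanning subgraphs with at most $(\frac{6}{5}+\eps)\opt$ edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we give a deterministic polynomial-time algorithm that approximates the smallest
two-vertex-connected spanning subgraph of an arbitrary graph within a factor of $\frac65+\eps$.
\end{abstract}

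\section{Introduction}

In the two-vertex-connected spanning subgraph problem (2VC), the input is a 2-connected graph $G=(V,E)$ with $n$ vertices.
The task is to keep all vertices and as few edges as possible without losing 2-connectivity.
We write $\opt(G)$ for the number of edges in a best solution.

We show how to find a solution with at most $(\frac65+\eps)\opt(G)$ edges, for any fixed $\eps>0$.
The algorithm is deterministic and needs no assumption on $G$.
Its running time is polynomial, with an exponent that grows very fast as $\eps$ tends to zero.

\boldnoindent{Previous work}
2VC is APX-hard \cite{czumaj}.
The ratio $\frac53$ of Khuller and Vishkin \cite{khuller} was lowered to $\frac32$ by Garg, Santosh and Singla \cite{garg}.
Heeger and Vygen \cite{heeger} reached $\frac{10}{7}$ in $O(n^3)$ time with a carefully chosen ear-decomposition.
They also explain why several earlier claims of better ratios were not established.

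The later improvements start from a spanning subgraph of minimum degree two and pay for its repair with credits.
In this way Bosch-Calvo, Grandoni and Jabal Ameli \cite{bosch} obtained $\frac43$.
Excluding certain short circuits from the initial subgraph led to $\frac{95}{72}+\eps$ (Kobayashi and Noguchi \cite{kn})
and to $\frac{21}{16}+\eps$ (Jabal Ameli, Kobayashi and Noguchi \cite{jkn}).
Jabal Ameli \cite{jabal} proved $\frac{13}{10}+\eps$.
Combined with an approximation scheme of Noguchi and Terao \cite{noguchi}, that work yields $\frac97+\eps$,
the best ratio in the literature that we know of.
For the edge-connectivity version of the problem, the same combination yields $\frac{59}{48}+\eps$.

\boldnoindent{Our approach}
The algorithm has two steps.
\begin{itemize}
\item[1.] We drop the connectivity requirement, charge a penalty for small end blocks and small components,
and minimize size plus penalty by local search (Section \ref{sec:search}).
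\item[2.] We make the result 2-connected, using long chords where they exist and enumeration where they do not (Section \ref{sec:complete}).
\end{itemize}
Most of the work is the analysis of step 1.
We first move the local optimum towards a comparison solution, without changing its size, until hardly any such move is left (Section \ref{sec:stable}).
Then we cut it into two-terminal networks of bounded size (Section \ref{sec:units}).
For these networks we prove two lower bounds on the comparison solution, whose sum gives the ratio $\frac65$ (Sections \ref{sec:units} and \ref{sec:lower}).
Vertices of large degree need special care, because an end block can be attached to its cut vertex by many edges.
Many of our moves would shrink such a block and raise the penalty, so these blocks require a separate count.

Performing neutral moves in parallel rounds, and tracing a late improvement back to a bounded exchange,
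is the method of the recent analysis of $k$-Opt for the $(1,2)$-TSP in \cite{kopt}; see also \cite{nguyen} for such bounded-round simulations.
Our penalties resemble the credits of \cite{bosch}.
We also use P\'osa's rotations \cite{posa} and Baker's shifting idea \cite{baker}.

\section{Blocks and networks}

Input graphs are simple and undirected. We identify an edge set $F\subseteq E$ with the graph $(V,F)$.
For a vertex set $X$, let $\Gamma_F(X)$ be the set of its neighbours outside $X$.
A nonempty set $X$ with $|\Gamma_F(X)|\le1$ is a \emph{pocket} of $F$.
Bridges and isolated vertices count as blocks.
An \emph{end block} is a block with at most one cut vertex, and its \emph{interior} consists of its other vertices.
For a block or component $B$, we write $|B|$ for its number of vertices.

\begin{lemma}\label{lem:mono}
Let $G_1$ be a subgraph of $G_2$, and suppose that every pocket of $G_2$ meets $V(G_1)$.
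Then every component of $G_2$ contains a component of $G_1$.
Moreover, one can injectively assign to every end block $B_2$ of $G_2$ an end block $B_1\subseteq B_2$ of $G_1$,
such that $B_1$ is a component of $G_1$ or its interior lies in the interior of $B_2$.
\end{lemma}

\begin{proof}
Components are pockets, which gives the first claim.
The interior $X$ of $B_2$ is a pocket too. So it contains a component $Y$ of $G_1$ or of $G_1-w$, where $w$ is the cut vertex of $B_2$.
Some end block $B_1$ of $G_1$ has its interior in $Y$, unless $Y\cup\{w\}$ spans a component of $G_1$ that is a single block; in that case we take this block.
The assignment is injective because $B_1$ meets $X$, and a vertex of $X$ lies in only one block of $G_2$.
\end{proof}

A \emph{network} is a graph $Z$ with two \emph{poles} $p,q$ such that $Z$ is the single edge $pq$ (a \emph{trivial} network) or $Z+pq$ is 2-connected.
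Its \emph{interior} is $Z^\circ:=V(Z)\setminus\{p,q\}$.
The blocks of a network form a path from $p$ to $q$.
A network with at least two blocks is a \emph{chain}, and its blocks are its \emph{links}.
A 2-connected network is a \emph{bead}. So every link is an edge or a bead.

\begin{proposition}[Tutte \cite{tutte}; see also \cite{chapuy}]\label{prop:tutte}
Every bead arises from a skeleton $S$ with the same poles $p,q$ by substituting networks for the edges of $S$.
Here either $S$ consists of at least two parallel edges, or $pq\notin E(S)$ and $S+pq$ is simple and 3-connected.
\end{proposition}

We fix such a representation for each bead, and call it \emph{parallel} or \emph{rigid}, respectively.
The \emph{parts} of a bead are the substituted networks, and the parts of a chain are its links.
The poles of the parts are the \emph{joints}. A joint is \emph{inner} unless it is $p$ or $q$.
A rigid bead has at least two inner joints.
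Removing one part from a bead (its edges and its interior) leaves a network with the same poles.
The \emph{pieces} of a nontrivial network are the network itself and, recursively, the pieces of its nontrivial parts.

\section{Local search with penalties}\label{sec:search}

Let $L\ge10$ be an integer, which we will choose proportional to $1/\eps$. Put
\[
M:=L^3,\qquad k:=M^2,\qquad \ell:=(2k)^{k+2},\qquad D:=\ell^5 .
\]
Throughout, $O(\cdot)$ hides only absolute constants.
We assume $n\ge3\ell$, since smaller instances can be solved by enumeration. Define
\[
\pen(F):=\sum_{\text{end blocks }B}\max\Bigl\{0,\,M-\frac{|B|}{M}\Bigr\}
+\sum_{\text{components }C}\max\Bigl\{0,\,3-\frac{|C|}{\ell}\Bigr\}
\]
and $\Phi(F):=|F|+\pen(F)$. Only end blocks with fewer than $k$ vertices are penalized.
In the situation of Lemma \ref{lem:mono} we have
\begin{equation}\label{eq:mono}
\pen(G_2)\ \le\ \pen(G_1).
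\end{equation}

We start from a 2-connected spanning subgraph $F$ with at most $2n$ edges, for example the nontrivial ears of an open ear-decomposition. Its penalty is zero.
As long as some $F'\subseteq E$ satisfies $|F\triangle F'|\le K$ and $\Phi(F')<\Phi(F)$, we replace $F$ by $F'$.
The constant $K$ depends only on $L$ and is fixed in Lemma \ref{lem:stable}.
All values of $\Phi$ are multiples of $1/(M\ell)$, so this takes polynomial time. Let $F_0$ be the result. Clearly $\Phi(F_0)\le2n$.

\begin{lemma}\label{lem:basic}
Every component of $F_0$ has more than $\ell$ vertices, and every vertex set $X$ spans at most $2|X|$ edges of $F_0$.
Every $F$ with $\Phi(F)\le2n$ has $O(n/M)$ end blocks.
\end{lemma}

\begin{proof}
Adding an edge that leaves a component with at most $\ell$ vertices would lower the penalty by at least 2.
Deleting a chord of a circuit does not change the vertex sets of the blocks, so no circuit of $F_0$ has a chord.
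Hence every subgraph of $F_0$ has a vertex of degree at most 2 (consider the end of a longest path). This gives the second claim.
Finally, at most $4n/M$ end blocks of $F$ have at most $k/2$ vertices, and the other end blocks have disjoint interiors of size $\Omega(k)$.
\end{proof}

The next three sections prove the following bound. Its hypothesis holds in particular when $H$ is 2-connected.

\begin{proposition}\label{prop:main}
Let $H\subseteq E$ be such that every pocket of $H$ is a pocket of $F_0\cup H$. Then
\[|F_0|\ \le\ \tfrac65|H|+O(n/M).\]
\end{proposition}

\section{How to obtain a stable edge set}\label{sec:stable}

Fix $H$ as in Proposition \ref{prop:main}. Since $|F_0|\le2n$, we may assume $|H|\le 2n$. Let $J:=F_0\cup H$.
The modifications in this section belong to the analysis only.

A vertex is \emph{heavy} if its degree in $J$ exceeds $D$, and \emph{light} otherwise.
We first make the penalty insensitive to the at most $8n/D$ heavy vertices.
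For each heavy vertex $h$, choose the following sets, each of which contains $h$.
\begin{itemize}
\item A set $T_h$ that is connected in $F_0$. It has $3\ell$ vertices if possible, and is a whole component of $F_0$ otherwise.
\item For each $w\in T_h\setminus\{h\}$, a set $T_{h,w}$ that is connected in $F_0-w$. It has $k$ vertices if possible, and is a whole component of $F_0-w$ otherwise.
\end{itemize}
Let $V^*$ be the union of all these sets, so $|V^*|=O(k\ell n/D)$.
Let $A\subseteq V^*$ consist of the heavy vertices and of all interiors of end blocks of $F_0$ that lie in some set $T_{h,w}$ with $|T_{h,w}|<k$.
Call $F\subseteq J$ \emph{admissible} if it agrees with $F_0$ on the edges inside $V^*$.

Define $\pen'$ like $\pen$, but omit the components that meet $A$ and the end blocks whose interior meets $A$.
Put $\Phi'(F):=|F|+\pen'(F)$.
In every graph that contains $F_0[V^*]$, each vertex of $A$ lies in a component with more than $\ell$ vertices.
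By Lemma \ref{lem:mono}, inequality \eqref{eq:mono} therefore holds for $\pen'$ as well, whenever $G_1$ contains $F_0[V^*]$.

\begin{lemma}\label{lem:heavy}
Every admissible $F$ satisfies $\Phi(F)-\Phi'(F)\le\Phi(F_0)-\Phi'(F_0)$.
\end{lemma}

\begin{proof}
We match each positive omitted term of $F$ with its own omitted term of $F_0$ that is at least as large.
A component of $F$ that meets $A$ contains some $T_h$. If it has fewer than $3\ell$ vertices, then $T_h$ is a component of $F_0$.

Now let $B$ be an end block of $F$ with $|B|<k$ whose interior $X$ meets $A$. It has a cut vertex $w$.
If $X$ contains a heavy vertex $h$, then $w\in T_h$ and $T_{h,w}\subseteq X$.
So $T_{h,w}$ is a component of $F_0-w$ with fewer than $k$ vertices, and it contains the interior of an end block of $F_0$.
Hence in every case $X$ meets the interior of an end block $B_0$ of $F_0$ that was used in the definition of $A$.
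All vertices of $B_0$ lie in $V^*$, so $B_0\subseteq B$.
Different blocks $B$ are edge-disjoint and thus yield different blocks $B_0$.
\end{proof}

An end block $B$ is \emph{short} if $|B|\le\ell$ and it has a cut vertex $t$. We call $t$ its \emph{gate}, and put
\[\omega(B):=\ell(\ell-|B|)+\deg_B(t).\]
Then $1\le\omega(B)\le\ell^2$, and a short block with more vertices has a smaller value. Our tie-breaker is
\[\Psi(F):=13\ell^2\,|F\cap H|-\sum_B\omega(B),\]
where the sum ranges over the short blocks whose interior avoids $A$.

Let $W\subseteq V\setminus V^*$ be connected in $J$, with $|W|\le\ell$.
A \emph{move at $W$} replaces an admissible $F$ by some $F'\subseteq J$ that differs from $F$ only in edges incident to $W$. Then $F'$ is admissible.
The move is \emph{improving} if $\Phi'(F')<\Phi'(F)$.
It is \emph{neutral} if $|F'|=|F|$, $\Phi'(F')=\Phi'(F)$, $\Psi(F')>\Psi(F)$, and all components of $F'$ have more than $\ell$ vertices.

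\begin{lemma}\label{lem:stable}
If $K$ is large enough, there are an admissible $F$ and a set $Q\subseteq V\setminus V^*$ with $|Q|\le n/D^2$ such that:
\begin{enumerate}
\item[(S1)] $|F|=|F_0|$, there are $O(n/M)$ end blocks in $F$, and all components of $F$ have more than $\ell$ vertices;
\item[(S2)] every improving or neutral move for $F$ is a move at a subset of $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Measure distances in the subgraph of $J$ induced by the light vertices. It has maximum degree at most $D$.
Whether a given penalty term or $\omega$-term occurs in $\Phi'$ or $\Psi$ depends only on the edges incident to a connected set of at most $3\ell$ light vertices.
(A heavy vertex adjacent to the interior of such a block is always a cut vertex, since its component is large.)
The same is true for the occurrence of a given component with at most $\ell$ vertices.
So moves at sets of distance more than $5\ell$ do not influence each other.

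Start with $F_0$ and perform $\rho$ rounds, where $\rho$ is a constant chosen below.
In each round, choose a maximal family of improving or neutral moves whose sets have pairwise distance more than $5\ell$, and apply them all.

Suppose that an improving move is chosen, and take one from the earliest such round.
Going backwards through the earlier rounds, collect every chosen move whose set is within distance $5\ell$ of a set collected so far, starting with the set of the improving move.
The collected moves involve a number of edges that is bounded in terms of $\ell$, $D$ and $\rho$. Let $K$ be this bound.
Apply only the collected moves to $F_0$, in their original order.
Each of them finds the same surroundings as in the full process, so it has the same effect on $\Phi'$.
Thus $\Phi'$ decreases, and by Lemma \ref{lem:heavy} so does $\Phi$. This contradicts the choice of $F_0$.

Hence all chosen moves are neutral. Each raises $\Psi$ by at least 1, and $-\ell^2n\le\Psi\le26\ell^2n$.
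So some round contains at most $27\ell^2n/\rho$ moves. Let $F$ be the edge set at the start of that round.
Let $Q$ be the union of all sets at which $F$ has an improving or neutral move.
By maximality, every vertex of $Q$ is within distance $6\ell$ of a set chosen in that round.
Therefore $|Q|\le n/D^2$ if $\rho$ is large enough in terms of $\ell$ and $D$.
Finally, $\Phi(F)\le\Phi(F_0)$ by Lemma \ref{lem:heavy}, and (S1) follows from Lemma \ref{lem:basic}.
\end{proof}

We fix these $F$ and $Q$ until the end of Section \ref{sec:lower}.

\section{How to cut the edge set into units}\label{sec:units}

In every end block of $F$ choose a \emph{root edge}, incident to the cut vertex if there is one. The ends of these edges are the \emph{roots}.
Every pocket of $F$ contains a root, because it contains the interior of an end block or all but at most one vertex of a component.

Call a vertex set \emph{tight} if it is connected in $F$, contains no root, and has exactly two neighbours in $F$.
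If two tight sets intersect or are adjacent, their union is tight.
For intersecting sets this follows from the submodularity of $|\Gamma_F(\cdot)|$.
For disjoint adjacent sets, each contains one of the two neighbours of the other.

A tight set is \emph{small} if it has at most $2k$ vertices or lies in a short block.
The union of all small tight sets induces a subgraph of $F$, whose components we call \emph{clusters}. Every cluster is tight.
As it contains no pocket, the edges of $F$ incident to it form a network whose poles are its two neighbours.
The clusters in a short block $B$ with root edge $tr$ are the components of $B-t-r$.

\begin{lemma}\label{lem:long}
If a cluster lies in no short block and has more than $2k$ vertices, then its network is a chain whose links have at most $2k+1$ vertices each.
\end{lemma}

\begin{proof}
The network has a connected interior, so it is a chain or a rigid bead.
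Let $v$ be any inner joint, and let $X$ be a small tight set containing $v$.

Suppose that the network is a rigid bead.
Deleting $\Gamma_F(X)$ destroys at most two vertices or edges of the skeleton.
By 3-connectivity, $v$ can still reach a pole unless $\Gamma_F(X)$ consists of the two poles.
Since $X$ contains no pole, $X$ is the whole cluster, which is too large.

So we have a chain, and $X$ has one neighbour on each side of $v$.
A link at $v$ remains connected when this neighbour is deleted. Hence at most one of its vertices lies outside $X$.
\end{proof}

If such a cluster has more than $7k$ vertices, we cut its chain at inner joints into subchains, each with more than $2k$ and at most $7k$ interior vertices.
The \emph{units} are these subchains, the networks of all other clusters, and the remaining edges of $F$ (as trivial networks).
The units partition $F$, and no pole of a unit is interior to another unit.
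Each nontrivial unit has a connected interior with at most $\ell$ vertices.

For a unit or a part $Z$, let $F-Z$ arise by deleting the edges and the interior of $Z$.
A unit $U$ is \emph{irregular} if it is a root edge, or if it lies in no short block and is of one of the following types:
\begin{enumerate}
\item[(i)] $|U^\circ|>k$;
\item[(ii)] $F-U$ has more components than $F$;
\item[(iii)] $F-U$ has an end block with fewer than $k$ vertices that is not an end block of $F$.
\end{enumerate}
All other units are \emph{regular}.

\begin{lemma}\label{lem:irregular}
There are $O(n/M)$ irregular units. Only $O(n/k)$ units are of type (i) or (iii).
\end{lemma}

\begin{proof}
There are $O(n/M)$ root edges and at most $n/k$ units of type (i).
We now consider only units that are not of type (i). Their poles lie in no small tight set.

Remove all such units of type (ii). The remaining components are the vertices of a forest whose edges are these units.
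Take a vertex of degree 1 or 2 in this forest, and add to its component the interiors of the incident units.
We get a connected set that contains a pole and has at most two neighbours.
So it contains a root or has more than $2k$ vertices.
No vertex of $G$ lies in more than two of these sets.
Thus the forest has $O(n/M)$ vertices of degree 1 or 2, and hence $O(n/M)$ edges.

Let $U$ be of type (iii), and let $Y$ be the interior of the end block in question.
Then $Y$ contains a pole $p$ of $U$, since otherwise the block would be an end block of $F$.
The set $Y\cup U^\circ$ is connected and has at most $2k$ vertices and at most two neighbours. So $Y$ contains a root $z$.
If $z$ were a root of a short block, then this block, which is intact in $F-U$, would be the end block in question.
Hence $z$ is one of the at most $2n/\ell$ roots of end blocks with more than $\ell$ vertices.
Within $Y$, it is joined to $p$ by a path of fewer than $k$ vertices, all of degree at most $2k$ in $F$.
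So there are at most $(2n/\ell)(2k)^{k+1}=n/k$ such units.
\end{proof}

Call a network \emph{removable} if it is a regular unit, or a part of a bead that is a piece of a unit.
Every chain among the pieces of a unit is removable, except for an irregular unit itself.

\begin{lemma}\label{lem:remove}
Let $Z$ be removable. Then $F-Z$ has as many components as $F$.
Every end block of $F-Z$ with fewer than $k$ vertices is an end block of $F$, or equals $B-Z$ for a short block $B$ containing $Z$.
If $Z$ lies in a short block $B$, then the end blocks of $F-Z$ are exactly $B-Z$ and the other end blocks of $F$.
\end{lemma}

\begin{proof}
For a regular unit outside the short blocks, this holds by definition.
If $Z$ is a unit in a short block $B$, then $B-Z$ consists of the root edge and of networks parallel to it, so it is a block.

Let $Z$ be a part of a bead $Z'$, and let $B$ be the block of $F$ that contains $Z'$. Recall that $Z'-Z$ is a network.
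If $B\ne Z'$, then $B-Z$ consists of two networks with the same poles, so it is a block, and no other block changes.
If $B$ is an end block that is not short, then $|B-Z|>\ell-7k\ge k$.
If $B=Z'$, then $B$ contains no root edge and so is not an end block. Hence both of its poles are cut vertices.
The blocks of $Z'-Z$ form a path between them, and no end block arises.
\end{proof}

A nontrivial unit is \emph{spoiled} if its interior meets $Q\cup V^*$, or if it lies in a short block whose interior meets $V^*$.
The other nontrivial units are \emph{good}.

\begin{lemma}\label{lem:rest}
All but $O(n/M)$ edges of $F$ lie in good units.
\end{lemma}

\begin{proof}
The spoiled units have $O(\ell^2)\cdot|Q\cup V^*|=O(n/M)$ edges.
If a regular trivial unit had an end outside $Q\cup V^*$, then deleting it would be an improving move at that end, contrary to (S2).
At most $D|Q|$ edges have an end in $Q$, and at most $2|V^*|$ edges of $F$ lie inside $V^*$ by Lemma \ref{lem:basic}.
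Lemma \ref{lem:irregular} bounds the remaining trivial units.
\end{proof}

For a piece $Z$ of a good unit, define
\begin{align*}
f(Z)&:=|E(Z)|,\\
i(Z)&:=\text{the number of edges of $H$ with one end in $Z^\circ$ and the other in $V(Z)$},\\
x(Z)&:=\text{the number of edges of $H$ between $Z^\circ$ and $V\setminus V(Z)$}.
\end{align*}
If $Z$ lies in a short block whose gate is a pole of $Z$, we call this pole \emph{the gate of $Z$}, and we call $Z$ a \emph{gate piece}. All other pieces are \emph{ordinary}.
A gate is a root, so all nontrivial parts of an ordinary piece are ordinary.

Let $Z$ be a chain with poles $p,q$. A \emph{rerouting at $p$} deletes at most three edges of $Z$ and adds equally many edges of $H\setminus F$ incident to $Z^\circ$.
The result must be a network with the same interior whose poles are $q$ and some vertex $y$. We allow $y=p$.

\begin{lemma}\label{lem:props}
Every good unit $U$ has the following properties.
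\begin{enumerate}
\item[(U1)] Every nonempty subset of $U^\circ$ has at least two neighbours in $H$.
\item[(U2)] If a piece of $U$ is a bead, then none of its parts is trivial.
\item[(U3)] Let a piece $Z$ of $U$ be a removable chain with poles $p,q$, where $q$ is not the gate of $Z$.
Then no rerouting at $p$ deletes an edge outside $H$.
If $p$ is the gate of $Z$, then no rerouting at $p$ has $y\ne p$.
\item[(U4)] $f(U)\le i(U)+x(U)+c(U)$, for numbers $c(U)\ge0$ whose sum over all good units is $O(n/M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pocket of $H$ is a pocket of $J\supseteq F$ and thus contains a root. This gives (U1).
Deleting a trivial part of a bead would be an improving move at $U^\circ$ by Lemma \ref{lem:remove}. This gives (U2).

For (U3), let $F'$ result from a rerouting. This is a move at $Z^\circ$.
The components of $F'$ are unions of components of $F$.
By Lemma \ref{lem:mono}, the end blocks of $F'$ contain distinct end blocks of $F-Z$.
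So by Lemma \ref{lem:remove}, the penalty could only rise through an end block $B'$ of $F'$ that contains $B-Z$, where $B$ is a short block containing $Z$.

In that situation $q$ lies in the interior of $B$.
If $y$ and $q$ were in different components of $F-Z$, then both $q$ and the gate would be cut vertices in $B'$, which is impossible.
So $F-Z$ contains a $q$-$y$-path, and this path starts with an edge of $B-Z$.
It lies in one block of $F'$ together with the rerouted network. Hence $B'$ contains $y$ and all vertices of $B$.

We conclude that $\Phi'(F')\le\Phi'(F)$. By (S2), we must have $\Psi(F')\le\Psi(F)$.
If an edge outside $H$ was deleted, then $|F\cap H|$ has grown.
The sum of the $\omega$-terms has grown by at most $12\ell^2$, because a new term needs an end of an exchanged edge in the interior of its block.
This is a contradiction.
Now suppose that $p$ is the gate of $B$ and $y\ne p$. Then $|F\cap H|$ has not dropped.
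Every end block other than $B$ is unchanged, has grown, or has ceased to be an end block.
The block $B$ has grown, has ceased to be an end block, or has kept its vertices and lost an edge at its gate.
The interior of $B$ avoids $A$, so the sum of the $\omega$-terms has dropped. This is again a contradiction.

For (U4), replace the edges of $U$ by all edges of $H$ incident to $U^\circ$.
By (U1) and \eqref{eq:mono}, the new value of $\pen'$ is at most $\pen'(F-U)$.
This move is not improving, so we can take $c(U):=\max\{0,\pen'(F-U)-\pen'(F)\}$.
If $U$ is regular, then $c(U)\le|U^\circ|/M+|U^\circ|/\ell$ by Lemma \ref{lem:remove}.
If $U$ is only of type (ii), then $c(U)\le6$.
In any case $c(U)\le2M+6$, since a new end block or component must contain a pole of $U$ (in its interior, for an end block).
By Lemma \ref{lem:irregular}, the sum is $O(n/M)+O(Mn/k)=O(n/M)$.
\end{proof}

\section{The second lower bound}\label{sec:lower}

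Property (U4) is our first lower bound on $H$. The second says that
\[\sigma(Z):=5\,i(Z)+2\,x(Z)-4f(Z)\]
is nonnegative for almost all good units. We prove it by induction over the pieces, keeping a reserve at the poles.

Call the edges of $H\setminus F$ \emph{missing}.
For a pole $v$ of a piece $Z$, let $d_Z(v)$ be the number of edges of $H$ between $v$ and $Z^\circ$. The \emph{reserve} $g_Z(v)$ is defined as follows.
\begin{itemize}
\item If $Z$ is ordinary, then $g_Z(v):=0$ if $d_Z(v)=0$, and $g_Z(v):=1$ if $d_Z(v)=1$ and this edge is in $F$. Otherwise $g_Z(v):=2$.
\item If $Z$ is a gate piece, then $g_Z(v):=0$ for the gate, and $g_Z(v):=2\min\{d_Z(v),2\}$ for the other pole.
\end{itemize}
The \emph{surplus} of a piece $Z$ with poles $p,q$ is $s(Z):=\sigma(Z)-g_Z(p)-g_Z(q)$.

\begin{lemma}\label{lem:count}
Let $Z$ be a piece of a good unit. If $Z$ is an irregular unit and a chain, then $\sigma(Z)\ge-4$. Otherwise:
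\begin{enumerate}
\item[(a)] $s(Z)\ge0$;
\item[(b)] $s(Z)\ge1$ if $Z$ is an ordinary chain with reserve $0$ at some pole, or an ordinary bead with reserve at most $1$ at some pole.
\end{enumerate}
\end{lemma}

Fix $Z$, with poles $p$ and $q$, and assume that the lemma holds for its nontrivial parts. We need some preparation for the induction step.

\boldnoindent{A formula for $\sigma$}
An edge of $H$ is \emph{new} if it is counted in $i(Z)$, but not in $i(Z')$ for any nontrivial part $Z'$.
For a joint $v$, let $m(v)$ count the missing edges at $v$ that do not lead into the interior of a part with pole $v$.
If $v$ is $p$ or $q$, we count only edges that lead into $Z^\circ$. Then
\[
\sigma(Z)=\sum_{Z'}\sigma(Z')+\#\{\text{new edges}\}+2\sum_{v}m(v)-4\,\#\{\text{trivial parts outside }H\},
\]
where $Z'$ ranges over the nontrivial parts and $v$ over the joints.
To check this, note that a new missing edge contributes 1, plus 2 at each of its ends (through $m(v)$ or $x(Z')$).
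A new edge in $F$ is a trivial part and contributes $5-4=1$.
An edge leaving $V(Z)$ contributes 2 to both sides.

We now group the terms by joints. In the following sums, $Z'$ ranges over the nontrivial parts with pole $v$. Put
\begin{align*}
\beta(v)&:=\textstyle\sum_{Z'}g_{Z'}(v)+2m(v)-2\,\#\{\text{trivial parts at $v$ outside $H$}\}&&\text{for inner joints $v$},\\
\gamma(v)&:=\textstyle\sum_{Z'}g_{Z'}(v)+2m(v)+\#\{\text{trivial parts at $v$ in $H$}\}&&\text{for $v\in\{p,q\}$}.
\end{align*}
By (U2), trivial parts occur only in chains.
Let $\nu$ be the number of new edges other than the first and last link of a chain.
Let $b\in\{0,1,2\}$ count how many of these two links are edges outside $H$; for a bead, $b=0$. Then
\begin{equation}\label{eq:sigma}
\sigma(Z)=T+\gamma(p)+\gamma(q)-2b,\qquad\text{where}\quad T:=\nu+\sum_{Z'}s(Z')+\sum_{v\text{ inner}}\beta(v).
\end{equation}
By (U1), every inner joint has at least two edges in $H$.
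Hence $\beta(v)\ge0$, and $\beta(v)\ge2$ if no part at $v$ is trivial. So all terms of $T$ are nonnegative.
Moreover $\gamma(v)\ge\min\{d_Z(v),2\}$ for both poles, except at a gate. If $Z$ is ordinary, then $\gamma(v)\ge g_Z(v)$.

\boldnoindent{Chains that start outside $H$}
For the next two lemmas, let $Z$ be a removable chain with joints $p=v_0,v_1,\dots,v_r=q$ and links $Z_1,\dots,Z_r$.
Suppose that $Z_1$ is an edge $e_0\notin H$ and that $q$ is not the gate of $Z$. All beads among the links are then ordinary.

Deleting the trivial links splits $Z$ into $\{p\}$ and \emph{nodes} $Y_1,\dots,Y_m$, in this order, with $q\in Y_m$.
Let $e_j$ be the link between $Y_j$ and $Y_{j+1}$.
An inner joint is \emph{buried} if all its edges in $H$ lead into the interior of one bead link.
A node is \emph{plain} if it is a single vertex, or a single bead whose poles other than $q$ are buried.
The \emph{value} of a node is the contribution of its beads and inner joints to $T$.

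An \emph{escape} is an edge of $H$ from $Z^\circ$ to a vertex outside $Z^\circ\cup\{q\}$.
A subset of $Z^\circ$ is \emph{closed} if no escape starts in it.
By (U1), at least two edges of $H$ leave a closed node, and all such edges are new.
The \emph{front} of $Z$ is the set $X:=\{v_1\}\cup Z_2^\circ$.
An edge into a node $Y_j$ is \emph{usable} unless it ends at $q$ and $Y_j\neq\{q\}$.
We make four observations.

\smallskip\noindent
(C1) \emph{A node that is not plain has value at least 2. If it contains two beads, its value is at least 3.}

Let $v$ be a pole of a bead link $Z'$. By (b), $g_{Z'}(v)+s(Z')\ge2$ whenever $g_{Z'}(v)\ge1$.
Suppose that $v$ is an inner joint that is not buried, and that its other link is an edge.
Either this edge is in $H$ or $m(v)\ge1$, so $\beta(v)\ge g_{Z'}(v)$. If $g_{Z'}(v)=0$, then $\beta(v)\ge2$.
If instead two beads meet at $v$, then $\beta(v)\ge2$. In this case either $\beta(v)\ge4$, or one of the two beads has positive surplus by (b).

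\smallskip\noindent
(C2) \emph{The front is closed. We have $r\ge3$, and some missing edge joins $X$ to $V(Z)\setminus V(Z_2)$. If $Y_1$ contains two beads, then $T\ge5$.}

Replacing $e_0$ by an escape from $X$ would violate (U3).
By (U1), $X$ has a neighbour in $H$ other than $v_2$. This gives the second sentence.
Now let $Z_2$ and $Z_3$ be beads. If two new edges start in $X$, then $T\ge5$ by (C1).
Otherwise apply (U1) to $X$ and to $V(Z_2)$. We see that $v_2$ has an edge of $H$ into $Z_2^\circ$ and one that leaves $V(Z_2)$.
The first gives $g_{Z_2}(v_2)+s(Z_2)\ge2$. The second gives $m(v_2)\ge1$ or $g_{Z_3}(v_2)+s(Z_3)\ge2$.
Together with $\nu\ge1$, we get $T\ge5$.

\smallskip\noindent
(C3) \emph{Suppose that $Y_1$ contains at most one bead and all other nodes are plain. If a usable missing edge $e$ joins $X$ to $Y_j$, where $j\ge2$, then $Y_{j-1}$ is closed.}

Otherwise replace $e_0$ and $e_{j-1}$ by $e$ and an escape from $Y_{j-1}$.
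The result runs through $Y_{j-1},\dots,Y_1,Y_j,\dots,Y_m$.
It enters and leaves each bead at different vertices, because no edge of $H$ leaves a bead at a buried pole.
(For $j=2$, note that $e$ starts in $X$ and the escape starts at $v_2$.)
So it is a network, contrary to (U3).

\smallskip\noindent
(C4) \emph{If all nodes are plain, then no usable missing edge joins $Y_j$ to $Y_{j+1}$.}

Otherwise one of the two nodes is a bead. Then $e_j$ has a buried end and so is not in $H$. Replacing it by the missing edge violates (U3).

\begin{lemma}\label{lem:one}
We have $T+\max\{0,\gamma(q)-2\}\ge3$. If $d_Z(q)\ge2$, then $T+\gamma(q)\ge6$. If $Z_r$ is an edge outside $H$, then $T\ge4$.
\end{lemma}

\begin{proof}
All claims hold if $T\ge4$. They also hold if $T\ge3$ and $Z_r$ is an edge of $H$, because then $d_Z(q)\ge2$ implies $\gamma(q)\ge3$.
By (C2), we may assume that $Y_1$ contains at most one bead. Then $q\notin Y_1$.
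If $Y_1$ is plain, it is closed and $\nu\ge2$. Otherwise it has value at least 2.

\case{Case 1} $Z_r$ is a bead and some new edge ends at $q$.

Then $T\ge2+s(Z_r)$ and $\gamma(q)=g_{Z_r}(q)+2m(q)$, with $m(q)\ge1$.
By (b), $g_{Z_r}(q)+s(Z_r)$ is at least 1, and it is at least 2 if $g_{Z_r}(q)\ge1$.
So $T+\gamma(q)\ge5$, and $T+\gamma(q)\ge6$ if $d_Z(q)\ge2$. This proves the claims.
In the remaining cases, all new edges are usable.

\case{Case 2} $Y_1$ is not plain.

Let $e$ be the missing edge from (C2). It shows that $T\ge3$.
Suppose that $T=3$ and that $Z_r$ is not an edge of $H$. Then $e$ is the only new edge, and all other nodes are plain.
By (U1), another edge of $H$ leaves $Y_1$. It must be an escape from $v_2$, so $Y_1$ is not closed.
By (C3), some later node is closed. But at least two new edges leave that node, a contradiction.

\case{Case 3} $Y_1$ is plain.

If some node is not plain, then $T\ge4$ by (C1). So let all nodes be plain. It suffices to find four new edges.

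Choose a missing edge $e$ from $Y_1$ to a node $Y_j$, with $j$ minimum.
Then $j\ge3$ by (C4), and $Y_{j-1}$ is closed by (C3).
If no edge of $H$ joins $Y_1$ and $Y_{j-1}$, then four different new edges leave these two nodes.

Otherwise $j=3$ and $e_1\in H$. So $Y_1=\{v_1\}$ and $Y_2=\{v_2\}$, and both are closed.
Let $e'\ne e_1$ be an edge of $H$ at $v_2$, and suppose that $e_1,e,e'$ are the only new edges.
By (U1), applied to $\{v_1,v_2\}$, the edges $e$ and $e'$ lead to different vertices.
If $e'$ ended in $Y_3$, then $Y_3$ would be a bead and $e'$ would be missing, contrary to (C4).
So $e'$ ends in a node $Y_{j'}$ with $j'\ge4$.

Consider replacing $e_0,e_2,e_{j'-1}$ by $e$, $e'$ and an escape from $Y_{j'-1}$.
The result runs through $Y_{j'-1},\dots,Y_3,v_1,v_2,Y_{j'},\dots,Y_m$.
It is a network unless $j'=4$, $Y_3$ is a bead, and the escape starts at the end $z$ of $e$.
By (U3), either $Y_{j'-1}$ is closed, or $j'=4$, $Y_3$ is a bead, and $Y_3-z$ is closed.
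Applying (U1) to this closed set yields a new edge other than $e$ that leaves $Y_{j'-1}$. It is the fourth new edge.
\end{proof}

\begin{lemma}\label{lem:two}
If $Z$ is ordinary and $Z_r$ is also an edge outside $H$, then $T\ge5$.
\end{lemma}

\begin{proof}
Now $Y_m=\{q\}$. Put $\mu:=m-1$. The observations (C1)--(C4) apply from both ends of $Z$. Let $X'$ be the front at $q$.
Suppose that $T\le4$. Then $Y_1$ and $Y_\mu$ contain at most one bead each, by (C2).

Call one of $Y_1,\dots,Y_\mu$ \emph{sealed} if no edge of $H$ joins it to $V\setminus V(Z)$.
A node that is closed with respect to either end is sealed.
At least two edges of $H$ leave each sealed node, and at least two leave any union of them.
So any $j$ sealed nodes are incident to at least $j+1$ new edges, all of which count in $\nu$.

We cannot have both an edge of $H$ from $X$ to $q$ and one from $X'$ to $p$.
Indeed, the first starts outside $X'$ and the second outside $X$.
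Exchanging them for $Z_1$ and $Z_r$ reverses the chain, contrary to (U3).
By (U1), applied to $Z^\circ$, we conclude:
\begin{equation}\label{eq:rev}
\text{some edge of $H$ leaves $Z^\circ$ from a vertex outside $X\cup X'$.}
\end{equation}
In particular $\mu\ge2$.

\case{Case 1} One of $Y_1$ and $Y_\mu$, say $Y_1$, is not plain.

Since $\nu\ge1$, all other nodes are plain by (C1). So $Y_\mu$ is sealed and $\nu=2$.
The missing edge from (C2) must therefore end in $Y_\mu$.
By (C3), $Y_{\mu-1}$ is sealed too, and $\nu\ge3$, a contradiction.

\case{Case 2} $Y_1$ and $Y_\mu$ are plain.

Both are sealed, so $\nu\ge3$. Hence all nodes are plain, and at most three are sealed.
By \eqref{eq:rev}, $\mu\ge3$.

Suppose that an edge of $H$ joins $Y_1$ and $Y_\mu$.
By (C3), $Y_{\mu-1}$ is closed with respect to one end, and $Y_2$ is closed with respect to the other.
So $\mu=3$, and no edge of $H$ leaves $Z^\circ$ from $Y_2$. This contradicts \eqref{eq:rev}.

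Otherwise the edges of $H$ that leave $Y_1$ or $Y_\mu$ are four in number and are the only new edges.
By the reversal argument and symmetry, we may assume that none of them joins $Y_1$ to $q$.
Choose a missing edge from $Y_1$ to a node $Y_j$, with $j$ minimum.
Then $3\le j\le\mu-1$, and $Y_{j-1}$ is closed by (C3).
Of the edges of $H$ that leave $Y_{j-1}$, at most one goes to $Y_1$ (namely $e_1$). So one goes to $Y_\mu$.
By (C3), applied from the other end, $Y_j$ is a fourth sealed node. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
We use \eqref{eq:sigma}. It always gives $\sigma(Z)\ge-4$. So we may assume that $Z$ is a bead or a removable chain.

\case{Case 1} $Z$ is a bead.

If $Z$ is rigid, then its inner joints give $T\ge4$.
This suffices both for ordinary pieces, where $s(Z)\ge T$, and for gate pieces, whose total reserve is at most 4.
If $Z$ is parallel, then all its parts have the same poles as $Z$. So $\gamma\ge g_Z$ at both poles, and $s(Z)\ge T\ge0$.
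If moreover $Z$ is ordinary with reserve at most 1 at a pole, then some part has reserve 0 there. By (b), $T\ge1$.

\case{Case 2} $Z$ is an ordinary chain.

If $b=2$, then $s(Z)\ge T-4\ge1$ by Lemma \ref{lem:two}.
If $b=1$, then $s(Z)\ge1$ by the first claim of Lemma \ref{lem:one}, because reserves are at most 2.
If $b=0$, then $s(Z)\ge T\ge0$. If in addition a pole has reserve 0, then the link at this pole is a bead with reserve 0 there, and $T\ge1$.

\case{Case 3} $Z$ is a chain with gate $p$.

Write $d:=d_Z(q)$. We have to show $\sigma(Z)\ge2\min\{d,2\}$.
If the last link is an edge outside $H$, then $\gamma(q)=2d$. In any case $\gamma(q)\ge\min\{d,2\}$.

\case{Case 3.1} The first link is an edge outside $H$.

We apply Lemma \ref{lem:one}. If $b=2$, then $\sigma(Z)\ge T+2d-4\ge2d$.
If $b=1$, then $\sigma(Z)\ge T+\gamma(q)-2$. This is at least $1$, $2$ and $4$ for $d=0$, $d=1$ and $d\ge2$, respectively.

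In the two remaining subcases it suffices to show $T+\gamma(p)\ge2$.
Then $\sigma(Z)\ge2d$ if $b=1$, and $\sigma(Z)\ge2+\min\{d,2\}$ if $b=0$.
Let $v_1$ be the first inner joint.

\case{Case 3.2} The first link is a bead.

This bead is a gate piece, so up to two edges of $H$ from $v_1$ into its interior count 2 each in $\beta(v_1)$.
If the second link is an edge outside $H$, then $\beta(v_1)\ge4-2$.
If it is an edge of $H$, then another edge of $H$ at $v_1$ contributes 2.
If it is a bead, then $\beta(v_1)\ge2$ as noted before. So $T\ge2$.

\case{Case 3.3} The first link is an edge of $H$.

Then $\gamma(p)\ge1$. If the second link is a bead, then $\beta(v_1)\ge1$, and we are done.
Otherwise consider a second edge of $H$ at $v_1$. It ends in $V(Z)$, since else exchanging it for the first link would violate the last sentence of (U3).
So it is new, and $\nu\ge1$ unless it is the last link.
If it is the last link, then $Z^\circ=\{v_1\}$, $d=1$, $b=0$, and $\sigma(Z)\ge\gamma(p)+\gamma(q)=2$.
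\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $U$ be a good unit. Lemma \ref{lem:count} gives $4f(U)\le5\,i(U)+2\,x(U)$, with an additive error of at most 4 if $U$ is irregular.
Add the inequality in (U4), and sum over all good units. With Lemma \ref{lem:irregular} we obtain
\[
5\sum_Uf(U)\ \le\ 6\sum_U\bigl(i(U)+\tfrac12x(U)\bigr)+O(n/M).
\]
An edge counted in $i(U)$ is counted for no other unit, and every other edge is counted in $x(U)$ for at most two units.
So the sum on the right is at most $|H|$. Now use Lemma \ref{lem:rest} and $|F|=|F_0|$.
\end{proof}

\section{How to obtain 2-connectivity}\label{sec:complete}

The graph $F_0$ has few end blocks, but it can have many cut vertices. We remove them in three stages.

\boldnoindent{Long chords}
Add $O(n/M)$ edges to make $F_0$ connected. Then, as long as some edge of $G$ lowers the number of blocks by at least $L$, add it.
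The result $F_1$ satisfies $|F_1|\le|F_0|+O(n/L)$. It has $O(n/M)$ end blocks by Lemmas \ref{lem:mono} and \ref{lem:basic}. Moreover,
\begin{equation}\label{eq:short}
\text{the ends of every edge of $G$ are joined by a path in $F_1$ that uses at most $L$ blocks.}
\end{equation}

\boldnoindent{Tubes}
A \emph{string} is a maximal sequence of blocks of $F_1$, each with exactly two cut vertices, in which consecutive blocks share a cut vertex that lies in no further block.
The block tree has $O(n/M)$ leaves. So there are $O(n/M)$ strings, and $O(n/M)$ blocks outside the strings.

Number the blocks of each string. Call those whose number is congruent to $a$ modulo $L^2+1$ \emph{separators}.
We choose $a$ so that the blocks within $L$ positions of a separator have $O(n/L)$ edges in total. This is possible by averaging.
The vertex set of the $L^2$ blocks between two consecutive separators is a \emph{tube} if it has at most $L^3$ vertices.
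Tubes are disjoint, and there are at most $n/L^2$ of them.
At most $n/L^3$ such sets are too large to be tubes.
Altogether, only $O(n/L)$ blocks lie outside the tubes.

For a tube $R$, let $R^-$ and $R^+$ be the vertex sets of its first $L$ and its last $L$ blocks. Call the other vertices of $R$ \emph{central}.
The vertices outside $R$ fall into two sides.
By \eqref{eq:short}, no edge of $G$ joins the two sides, and edges from the sides into $R$ end in $R^-$ and $R^+$, respectively.
Also by \eqref{eq:short}, if a central vertex $w$ is a cut vertex of $F_1$, then every edge of $G$ between the two components of $F_1-w$ lies inside $R$.
Such an edge exists, so $G[R]$ has no central cut vertex. Hence $G[R]$ has at most $2L+1$ blocks.

By enumeration, find a smallest edge set $S_R\subseteq E(G[R])$ whose blocks on $R$ have the same vertex sets as those of $G[R]$.
Replace $F_1[R]$ by $S_R$, for every tube $R$. The resulting graph $F_2$ is connected and has $O(n/L)$ blocks.

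\boldnoindent{The remaining cut vertices}
As long as the graph is not 2-connected, add an edge of $G$ that lowers the number of blocks.
This adds $O(n/L)$ edges. We output the result.

\medskip
In the following two lemmas, $H^*$ is an optimum solution, and $|H^*[R]|$ and $|F_1[R]|$ count edges.

\begin{lemma}\label{lem:tube}
For every family of tubes, $\sum_R|S_R|\le\sum_R|H^*[R]|+O(n/L)$.
\end{lemma}

\begin{proof}
Let $S$ be the graph on $R$ that consists of $H^*[R]$, $F_1[R^-]$ and $F_1[R^+]$. Let $w$ be central.
In $H^*-w$, every vertex of $R\setminus\{w\}$ reaches $R^-\cup R^+$ without leaving $R$.
A path between the two sides contains a path from $R^-$ to $R^+$ inside $R$.
So $S-w$ is connected, and so is $S$.

Thus all cut vertices of $S$ lie in $R^-\cup R^+$.
The interior of every end block of $S$ meets $R^-\cup R^+$ too, since otherwise it would be a pocket of $H^*$ with a neighbour that separates it from the rest.
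Hence $S$ has at most $2|R^-\cup R^+|$ blocks, and adding that many edges gives it the same blocks as $G[R]$.
The claim follows from the choice of $a$.
\end{proof}

Call a tube \emph{thin} if $|F_1[R]|\le|S_R|$, and put $\Delta:=\sum_{R\text{ thin}}(|S_R|-|F_1[R]|)$.
Then $\Delta\ge0$ and $|F_2|\le|F_1|+\Delta$.
The next lemma shows that this extra cost can be subtracted from the solution with which we compare $F_0$.

\begin{lemma}\label{lem:compare}
There is a set $H\subseteq E$ with $|H|\le\opt(G)-\Delta+O(n/L)$ such that every pocket of $H$ is a pocket of $F_0\cup H$.
\end{lemma}

\begin{proof}
Obtain $H'$ from $H^*$ by replacing $H^*[R]$ by $F_1[R]$ for every thin tube $R$.
Each $F_1[R]$ is connected. So $H'$ is connected, and $H'-w$ is connected unless $w$ is a cut vertex of $F_1[R]$ for some thin tube $R$.
For such a $w$, the graph $H'-w$ has at most two components.

If $w$ is central, then $H'$ has no edge between the two components of $F_1-w$.
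So $H'-w$ and $F_1-w$ have the same components.
If $w$ is not central and $H'-w$ is disconnected, we add an edge of $G$ that joins its two components.
This adds at most $2L$ edges per tube. Let $H$ be the result.

For every $w$, the graph $H-w$ is connected or has the same components as $F_1-w$.
Since $F_0\subseteq F_1$, adding $F_0$ does not change these components. This proves the claim about pockets.
The bound on $|H|$ follows from Lemma \ref{lem:tube}.
\end{proof}

\section{The approximation ratio}

\begin{theorem}
For every fixed $\eps>0$, 2VC admits a deterministic polynomial-time $(\frac65+\eps)$-approximation algorithm.
\end{theorem}

\begin{proof}
Compute $F_0$ as in Section \ref{sec:search}, and complete it as in Section \ref{sec:complete}.
For fixed $L$, both steps take polynomial time, and the output is a 2-connected spanning subgraph of $G$.
Apply Proposition \ref{prop:main} to the set $H$ from Lemma \ref{lem:compare}. The number of edges in the output is at most
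\begin{align*}
|F_0|+\Delta+O(n/L)\ &\le\ \tfrac65\bigl(\opt(G)-\Delta\bigr)+\Delta+O(n/L)\\
&\le\ \tfrac65\opt(G)+O(n/L).
\end{align*}
Since $\opt(G)\ge n$, it suffices to choose $L$ as a large enough constant times $1/\eps$.
\end{proof}

We do not know whether the ratio $\frac65$ is tight for this algorithm.
Our two lower bounds, however, can be tight at the same time.
Consider a long chain of 5-circuits joined by edges outside $H$.
If $H$ contains four edges of each circuit and continues from both ends of this path to vertices outside the chain, then each circuit contributes $f=6$, $i=4$ and $x=2$.
This gives both $f=i+x$ and $4f=5i+2x$, so a better ratio would need a further inequality.

\end{document}
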